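\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,slashed,esint,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\bfx}{{\bf x}}
\newcommand{\bfy}{{\bf y}}
\newcommand{\bfv}{{\bf v}}
\newcommand{\bfu}{{\bf u}}
\newcommand{\bfp}{{\bf p}}
\newcommand{\bfV}{{\bf V}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calY}{\mathcal Y}
\newcommand{\snabla}{{\slashed{\nabla}}}
\newcommand{\ecc}{\mathsf e}
\newcommand{\sg}{\mathsf g}
\newcommand{\scE}{\mathscr E}
\newcommand{\tE}{\tilde{\mathscr E}}
\newcommand{\Et}{\widetilde{\mathscr E}_{\mathrm{tidal}}}
\newcommand{\Eo}{\widetilde{\mathscr E}_{\mathrm{orbital}}}
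\newcommand{\Es}{\mathscr E_*}

\begin{document}
\title[Tidal Capture]{On the Threshold for Tidal Capture in Newtonian Two-Body Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a distant encounter of two self-gravitating incompressible fluid balls with free boundaries. Miao and Shahshahani followed this motion up to the closest approach, where the tidal energy can exceed the total energy, and asked whether the bodies are captured. We continue the solution for an exponentially long time past the closest approach. Almost all of the tidal energy is returned to the orbit. The part which remains is exponentially small but not zero, and we compute it asymptotically for the full Euler--Poisson system. This gives the sharp threshold on the incoming speed below which the bodies leave the encounter with negative orbital energy. Below the threshold they must turn around and come back, unless the solution breaks down or the bodies are greatly stretched first. After a small perturbation of the incoming data we prove the return unconditionally, which gives classical solutions exhibiting tidal capture.
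\end{abstract}

\maketitle

\section{Introduction}

Two point masses which arrive from infinity with nonzero speed move on hyperbolas and separate forever. Two fluid bodies can behave differently, since energy taken from the orbit can be stored in their oscillations. If enough energy is stored, the bodies become bound. This mechanism, called \emph{tidal capture}, was proposed by Fabian, Pringle and Rees \cite{FPR}.

We study it in the model of Miao and Shahshahani \cite{MS}. The bodies $\calB_1(t)$ and $\calB_2(t)=-\calB_1(t)$ have constant density, mass $M$, and the volume of a ball of radius $R$. We use units in which $GM=R=1$, so energies per unit mass are measured in units of $GM/R$ and times in units of $\sqrt{R^3/GM}$. The velocity $\bfv$ is odd in $\bfx$, and
\begin{equation}\label{euler}
\begin{cases}
\bfv_t+\bfv\cdot\nabla\bfv=-\nabla(\bfp+\psi_1+\psi_2),\quad \nabla\cdot\bfv=0,\quad\nabla\times\bfv=0&\text{in }\calB_j(t),\\
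\bfp=0,\quad (1,\bfv)\text{ is tangent to the moving boundary}&\text{on }\partial\calB_j(t),
\end{cases}
\end{equation}
where $\psi_j(t,\bfx)=-\fint_{\calB_j(t)}|\bfx-\bfy|^{-1}d\bfy$. Let $\bfx_1$ be the center of mass of $\calB_1$. As in \cite{MS}, the conserved energy is written as $\tE=\Eo+\Et$, with
\[
\Eo=\frac12|\bfx_1'|^2+\frac12\fint_{\calB_1}\psi_2,\qquad
\Et=\frac12\fint_{\calB_1}|\bfv-\bfx_1'|^2+\frac12\fint_{\calB_1}\psi_1+\frac35 .
\]
As $t\to-\infty$ the bodies are round, and $\bfx_1$ has speed $v_0>0$ and impact parameter $b$. Thus $\tE=\frac12v_0^2$. The corresponding point mass orbit has eccentricity $\ecc$ and distance at closest approach $r_+$, where
\[
p:=\frac1{bv_0^2},\qquad \ecc=\sqrt{1+16p^{-2}},\qquad r_+=\frac{\ecc-1}{4v_0^2}.
\]
We set $\eta=|\bfx_1|^{-1}$ and $\eta_+=r_+^{-1}$.

The main theorem of \cite{MS}, which builds on a linear analysis of Christodoulou, concerns the regime $p\gg1$, $r_+\gg1$. It states that the solution is regular up to the first closest approach, and that $\Et\approx\eta^6$ near that point. In particular $\Eo$ is negative there when $\eta_+^5p^2$ is large. It is pointed out in \cite[Remark 1.3]{MS} that capture would follow if the tides kept a definite fraction of their size afterwards. We know of no rigorous result on the motion after the closest approach.

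Our goal is to determine how much energy the tides keep. We fix any $p_0>0$ and assume throughout that $p\geq p_0$. All constants depend only on $p_0$ unless stated otherwise. Let
\begin{equation}\label{Estar}
\tau:=\frac1{4v_0^3}\Big(\frac4p-\arctan\frac4p\Big)\approx\eta_+^{-\frac32},\qquad
\Es:=\frac{16\pi}{25\sqrt5}\,\frac{(1+\ecc)^{\frac32}}{\ecc^4}\,\eta_+^{-\frac32}\exp\Big(-\frac{4\tau}{\sqrt5}\Big),
\end{equation}
and let $\epsilon:=\sqrt{\Es}$ and $t_1:=\epsilon^{-9/10}$. Our main result is the following.

\begin{theorem}\label{main}
There are $C,c>0$ such that if $r_+\geq C$, then \eqref{euler} has a classical solution on $(-\infty,c\epsilon^{-1}]$ which is asymptotic as $t\to-\infty$ to two round balls on the point mass orbit. The origin of time can be chosen so that $|\bfx_1|$ decreases for $t<0$ and increases for $t>0$. On the whole interval
\begin{equation}\label{adiabatic}
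\sqrt{\Et}=\frac{\sqrt3}{16}\,\eta^3\big(1+O(\eta_+^{3/2})\big)+O(\epsilon),
\end{equation}
where the last term is absent for $t\leq0$. For $t_1\leq t\leq c\epsilon^{-1}$,
\begin{equation}\label{residual}
\Et=\Es\big(1+O(\eta_+^{3/10})\big).
\end{equation}
\end{theorem}

Thus the sign of the orbital energy after the encounter is decided by comparing $\tE$ with $\Es$, rather than with $\eta_+^6$. The next theorem shows that this sign determines the later motion.

\begin{theorem}\label{threshold}
Suppose the solution of Theorem \ref{main} continues as a classical solution to $(-\infty,T)$, $T\leq\infty$, with $\operatorname{diam}\calB_1\leq10$.
\begin{enumerate}
\item If $\tE\geq(1+C\eta_+^{3/10})\Es$, then \eqref{residual} holds and $\frac d{dt}|\bfx_1|\geq(\tE-\Es)^{1/2}$ on $[t_1,T)$.
\item Suppose $\tE\leq(1-C\eta_+^{3/10})\Es$. Let $t_2>t_1$ be the first time at which $|\bfx_1|$ returns to the value $|\bfx_1(t_1)|$, or $t_2=T$ if there is no such time. Then $t_2\leq t_1+3(\Es-\tE)^{-3/2}$. On $[t_1,t_2)$ we have \eqref{residual} and
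\[
\Eo\leq-\tfrac12(\Es-\tE),\qquad |\bfx_1|\leq\tfrac12(\Es-\tE)^{-1}.
\]
\end{enumerate}
\end{theorem}

The return takes a time of order at least $\epsilon^{-3}$, which exceeds the lifespan in Theorem \ref{main}. We can reach this time after a small change of the data.

\begin{theorem}\label{capture}
Suppose $r_+\geq C$ and $v_0^2\leq\Es$. There is a classical solution of \eqref{euler} on an interval $[-t_1,t_2]$, $t_2>t_1$, with the following properties. At $t=-t_1$ the vectors $\bfx_1$ and $\bfx_1'$ agree with those of Theorem \ref{main} up to a relative error $O(\epsilon^{1/4})$, and
\[
\Et=O(\eta_+^{3/5}\Es),\qquad \Eo=\tfrac12v_0^2+O(\eta_+^{3/10}\Es).
\]
On $[t_1,t_2]$ the distance $|\bfx_1|$ increases to a maximum comparable to $\Es^{-1}$ and then decreases to $|\bfx_1(t_1)|$. In particular, if $\frac12\Es\leq v_0^2\leq\Es$, the bodies arrive with positive orbital energy and are captured.
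\end{theorem}

\begin{remark}
When $\tE\approx\Es$, the number $\ecc-1$ is exponentially small. In physical units the critical speed is therefore given, up to a factor $1+O(\eta_+^{3/10})$, by
\[
v_*^2=\frac{64\sqrt{10}\,\pi}{125}\,\frac{GM}R\Big(\frac{r_+}R\Big)^{\frac32}\exp\Big(-\frac{16\sqrt{10}}{15}\Big(\frac{r_+}R\Big)^{\frac32}\Big).
\]
In the families $v_0\sim b^{-a}$, $\frac67\leq a<1$, $b\to\infty$, of \cite[Remark 1.2]{MS}, the energy $\tE$ is comparable to a power of $\eta_+$. The orbital energy then becomes positive again after the encounter. If instead $r_+$ is fixed and $v_0\to0$, we are in case (2) of Theorem \ref{threshold}. The data of \cite{MS}, which are round at a large finite distance, are treated in Remark \ref{finite}.
\end{remark}

\begin{remark}
We do not prove that the unperturbed solution of Theorem \ref{main} stays regular until the bodies return. For that solution the return is conditional, as stated in Theorem \ref{threshold}. The perturbation in Theorem \ref{capture} removes the free oscillations of degree at least three, which we cannot control for a time $\epsilon^{-3}$. We also make no claim about the second encounter.
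\end{remark}

\subsection{Discussion of the Proof}
The number $\Es$ is the leading term predicted by the linear theory of Press and Teukolsky \cite{PT}. See \cite{LRS} for incompressible bodies, and \cite{Lai} for the oscillatory integrals that occur. The difficulty is that the nonlinear terms, which lose derivatives, are only polynomially small in $\eta_+$, while the effect to be detected is exponentially small.

\subsubsection{Complex time}
We compare the incoming solution with its mirror image, which is round at $t=+\infty$. Their difference is computed near the singularity $t=i\tau$ of the point mass orbit, where it is no longer exponentially small, and is then carried down to $t=0$. This is the usual strategy for the splitting of separatrices \cite{GL}. It was carried out for semilinear Klein--Gordon equations in \cite{GGSZ}.

Two obstacles are specific to our problem. First, the multipole expansion of the tidal force diverges well before $t$ gets close to $i\tau$. We avoid this by using a frame which rotates with angular velocity $\kappa\approx\tau^{-1}\log\tau$. At complex times this is a complex rotation, and it makes the entire tidal force small and integrable. Second, in imaginary time the linear part gains half a derivative, and the nonlinearity loses more. We pay for the loss by interpolating with an analytic bound, at a frequency proportional to the distance from $i\tau$.

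All estimates are in analytic norms with a decreasing radius. For water waves, lifespans inversely proportional to the amplitude were obtained in such norms in \cite{ABZ}.

\subsubsection{The bound arc}
The oscillation left by the encounter has degree two to leading order, so it is close to one of the exact ellipsoidal solutions of Dirichlet and Riemann \cite{Chandra}. The linearized equations about an ellipsoid decouple according to polynomial degree, a classical fact (see \cite{Leb}). A normal form in each degree then yields the lifespan $\epsilon^{-3}$ for well-prepared data.

\subsection{Organization of the Paper}
Section \ref{sec:eq} reduces \eqref{euler} to a system on the sphere. In Section \ref{sec:in} we construct the incoming solution for complex times. Theorems \ref{main} and \ref{threshold} are proved in Section \ref{sec:tidal}, and Theorem \ref{capture} in Section \ref{sec:arc}. Appendix \ref{app} contains the product and elliptic estimates.

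\section{The Equations on the Sphere}\label{sec:eq}

\subsection{The Reduced System}
We write $\omega$ for a point of $\mathbb S^2$, $\snabla$ for the gradient on $\mathbb S^2$, and $\langle f\rangle$ for the mean of $f$. The component of $f$ in the space $\calY_\ell$ of spherical harmonics of degree $\ell$ is $f_\ell$, and $|f_\ell|$ is its $L^2$ norm for the normalized measure. All functions are even in $\omega_3$, so the orbit stays in the horizontal plane. Let $X=2\bfx_1$, $r=|X|$, and
\[
\calB_1=\bfx_1+D,\quad D=\{\varrho\omega:0\leq\varrho<e^{h(\omega)}\},\quad \bfv(\bfx_1+\bfy)=\bfx_1'+\nabla\phi(\bfy).
\]
Let $\varphi$, $\bfu$ and $\Psi$ be the values of $\phi$, $\nabla\phi$ and $\psi_1(\bfx_1+\cdot)$ at $\bfy=e^h\omega$. The conditions $|D|=\frac{4\pi}3$, $\int_D\bfy=0$, $\int_D\nabla\phi=0$, and a normalization of $\phi$, read
\begin{equation}\label{constraints}
\langle e^{3h}\rangle=1,\qquad\langle e^{4h}\omega\rangle=0,\qquad\langle e^{2h}\snabla\varphi\rangle=0,\qquad\langle\varphi\rangle=0 .
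\end{equation}
With $k(X)=|X|^{-1}$ and $k_2(X,\bfy)=k(X+\bfy)-k(X)-\bfy\cdot\nabla k(X)$, define
\[
W=\fint_D\fint_Dk_2(X,\bfy'+\bfy''),\qquad
\calT=\fint_Dk_2(X,\bfy+\bfy')\,d\bfy'-\bfy\cdot\fint_D\fint_D(\nabla_\bfy k_2)(X,\bfy'+\bfy''),
\]
where $\bfy=e^h\omega$. Up to a constant, $\calT=-\psi_2-\bfx_1''\cdot\bfy$. The kinematic condition, Bernoulli's law modulo constants, and Newton's law become
\begin{equation}\label{surface}
\begin{gathered}
h_t=e^{-h}\bfu\cdot(\omega-\snabla h),\qquad
\varphi_t=\tfrac12\bfu\cdot\bfu-e^{-h}\bfu\cdot\snabla\varphi-\Psi+\calT,\\
\ddot X=2\nabla k(X)+2\nabla_XW .
\end{gathered}
\end{equation}
Our unknown is $u=\sum_{\ell\geq2}(h_\ell,\varphi_\ell)$. By the implicit function theorem, \eqref{constraints} determines the components of degree $0$ and $1$ as holomorphic functions of $u$ which vanish to second order.

\begin{lemma}\label{lem:equiv}
A small real solution of \eqref{constraints}, of Newton's law, and of the components of degree $\ell\geq2$ of the first two equations in \eqref{surface} gives a solution of \eqref{euler}.
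\end{lemma}

\begin{proof}
The first two equations hold up to defects $f,f'\in\calY_0+\calY_1$. Differentiating the first two constraints, and using the third, gives $\langle e^{3h}f\rangle=0$ and $\langle e^{4h}\omega f\rangle=0$. Hence $f=0$. Define $\bfp$ by Bernoulli's law, so that Euler's equation holds and $\bfp=-f'$ on the boundary up to a constant. Integrating Euler's equation over the body and using Newton's law gives $\int\nabla\bfp=0$. This says $\langle e^{2h}\snabla f'\rangle=0$, so $f'$ is constant.
\end{proof}

To first order, moving the point of evaluation changes $\Psi$ by $h_\ell$, and the added layer of mass changes it by $-\frac3{2\ell+1}h_\ell$. The linear part of the system is therefore
\[
(Lu)_\ell=(\ell\varphi_\ell,-g_\ell h_\ell),\qquad g_\ell=\frac{2(\ell-1)}{2\ell+1},\qquad\lambda_\ell:=\sqrt{\ell g_\ell},\qquad\lambda:=\lambda_2=\frac2{\sqrt5}.
\]
It acts on $u_\ell^\pm:=\sqrt{g_\ell}\,h_\ell\pm i\sqrt\ell\,\varphi_\ell$ as multiplication by $\mp i\lambda_\ell$. With $Z_1=X_1+iX_2$ and $Z_2=X_1-iX_2$, the reduced system is
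\begin{equation}\label{system}
\dot u=Lu+N(u)+F(X,u),\qquad\ddot Z_j=Z_j\big(-2r^{-3}+K_j(X,u)\big),\quad j=1,2.
\end{equation}
Here $F=\sum_{\ell\geq2}(0,\calT_\ell)$, $K_1=4r^{-2}Z_2\partial_{Z_2}W$ and $K_2=4r^{-2}Z_1\partial_{Z_1}W$. The system is invariant under rotations about the vertical axis, under reflections in vertical planes, and under time reversal.

From now on $u$, $Z_1$ and $Z_2$ may be complex. Then $Z_1$ and $Z_2$ are independent, and $r$ is a branch of $\sqrt{Z_1Z_2}$.

\subsection{Estimates on the Linear and Nonlinear Terms}
For $\sigma\geq0$ and $0\leq\gamma\leq1$ let
\[
\|u\|_{\sigma,s,\gamma}=\sup_{\ell\geq2}e^{\sigma\ell}\ell^sE_\ell,\qquad E_\ell^2=g_\ell|h_\ell|^2+\min(\ell,\gamma^{-2})|\varphi_\ell|^2 .
\]
For $\gamma=0$ the group $e^{tL}$ is isometric and $L^{-1}$ is bounded. We have
\begin{equation}\label{compare}
\|u\|_{\sigma,s,1}\leq\|u\|_{\sigma,s,\gamma}\leq\|u\|_{\sigma,s,0}\leq\|u\|_{\sigma,s+\frac12,1}.
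\end{equation}
The purpose of $\gamma$ is to reduce the loss in $N$ to one derivative.

\begin{lemma}\label{lem:nonlinear}
Let $0\leq\sigma\leq5$, $4\leq s\leq6$, $0<\gamma\leq1$, and write $\|\cdot\|_s=\|\cdot\|_{\sigma,s,\gamma}$. The following hold with absolute constants.
\begin{enumerate}
\item $N$ is holomorphic on the ball $\|u\|_s<c\gamma$, $N(0)=0$, and on this ball
\[
\|N(u)-N(u')\|_{s-1}\lesssim(\|u\|_s+\|u'\|_s)\|u-u'\|_s .
\]
\item For $\min_j|Z_j|\geq C$ and $\|u\|_s<c$, the quantities $F$, $W$, $r^2K_j$ are holomorphic in $(\log Z_1,\log Z_2,u)$. With $F$ measured in $\|\cdot\|_{s-1}$, they and their derivatives of any fixed order are $O(\delta_X)$, where
\[
\delta_X:=|r|^{-1}\max_j|Z_j|^{-2}.
\]
Moreover $W$ and $K_j$ vanish at $u=0$, and $\calT(X,0)=k_2(X,\omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the algebras $\calA^{\sigma,s,\gamma}$ of Appendix \ref{app}. The norm $\|u\|_s$ controls $h$ in $\calA^{\sigma,s,1}$ and $\varphi$ in $\calA^{\sigma,s,\gamma}$.

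(1) Apply Lemma \ref{lem:elliptic} in $\calA^{\sigma,s-1,1}$. It shows that the nonlinear parts of $h_t$ and of $\snabla\Psi$ are $O(\|u\|_s^2)$ in this algebra. The nonlinear part of $\Psi$ is then $O(\|u\|_s^2)$ in $\calA^{\sigma,s,1}\subset\calA^{\sigma,s-1,\gamma}$, modulo constants. For the remaining terms apply the same lemma in $\calA^{\sigma,s-1,\gamma}$. This is allowed because $h$ and $\snabla h$ have norm $O(\gamma^{-1}\|u\|_s)=O(c)$ there. Since $\snabla\varphi$ and $\bfu$ are $O(\|u\|_s)$ in this algebra, we get $\|N(u)\|_{s-1}\lesssim\|u\|_s^2$. Cauchy's estimate gives the Lipschitz bound after decreasing $c$.

(2) We have
\[
k(X+\bfy)=r^{-1}\Big[\Big(1+\frac{y_1+iy_2}{Z_1}\Big)\Big(1+\frac{y_1-iy_2}{Z_2}\Big)+\frac{y_3^2}{Z_1Z_2}\Big]^{-\frac12}.
\]
If $\bfy$ is bounded in $\calA^{\sigma,s,1}$ and $\min|Z_j|$ is large, the Taylor series converges in this algebra, and $k_2$ and $\nabla_\bfy k_2$ are $O(\delta_X)$. The averages depend holomorphically on $h$, since $\fint_Df=3\int_0^1\varrho^2\langle e^{3h}f(\varrho e^h\omega)\rangle d\varrho$. Derivatives are bounded by Cauchy's estimate. The last assertions follow from the mean value property.
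\end{proof}

Let $\Omega=\omega_1\partial_2-\omega_2\partial_1$, and let $L_\kappa=L+\kappa\Omega$ for real $\kappa$.

\begin{lemma}\label{lem:linear}
Suppose $0<\gamma(t)\leq1$, $|\dot\gamma|\leq1$ and $\dot\sigma=-3\gamma$. If $\dot u=L_\kappa u+G+G'$ on $[t_0,t]$, then
\[
\|u(t)\|_{\sigma,4,\gamma}\leq\|u(t_0)\|_{\sigma,4,\gamma}+\sup_{[t_0,t]}\gamma^{-1}\|G\|_{\sigma,3,\gamma}+\int_{t_0}^t\|G'\|_{\sigma,4,\gamma},
\]
where $\sigma$ and $\gamma$ are evaluated at the same time as the function being measured.
\end{lemma}

\begin{proof}
The operator $\Omega$ is skew-adjoint on $\calY_\ell$. The homogeneous equation therefore conserves $E_\ell$ while $\ell\leq\gamma^{-2}$. While $\ell>\gamma^{-2}$ it gives
\[
E_\ell\dot E_\ell\leq g_\ell\ell|h_\ell||\varphi_\ell|+\gamma^{-3}|\varphi_\ell|^2\leq2\gamma\ell E_\ell^2 .
\]
Hence $f=e^{\sigma\ell}\ell^4E_\ell$ satisfies $\dot f\leq-\gamma\ell f+\ell\|G\|_{\sigma,3,\gamma}+\|G'\|_{\sigma,4,\gamma}$, and we integrate.
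\end{proof}

We finally record the energies of a real solution. The kinetic part of $\Et$ is $\frac32\langle\varphi e^{3h}h_t\rangle$. Its potential part vanishes at $h=0$ and has first variation $3\langle\Psi e^{3h}\dot h\rangle$, in which the mean of $\Psi$ drops out because the volume is fixed. It follows that
\begin{equation}\label{quadratic}
\Et=\|u\|_E^2+O(\|u\|_{0,4,1}^3),\qquad\|u\|_E^2:=\frac32\sum_{\ell\geq2}|u_\ell^+|^2 .
\end{equation}
The point mass energy $\scE_1=\frac18|\dot X|^2-\frac1{2r}$ satisfies
\begin{equation}\label{E1}
\scE_1=\tE-\Et+\tfrac12W,\qquad\dot\scE_1=\tfrac12\dot X\cdot\nabla_XW,\qquad
\tfrac12\tfrac{d^2}{dt^2}r^2=8\scE_1+\tfrac2r+2X\cdot\nabla_XW .
\end{equation}

\section{The Incoming Solution in Complex Time}\label{sec:in}

\subsection{Estimates on the Point Mass Orbit}
Let $X^K$, with coordinates $Z_j^K$ and length $r_K$, be the point mass orbit. We normalize it so that the closest approach is at $t=0$, with $Z_j^K(0)=q:=2r_+\approx\tau^{2/3}$, and so that it turns counterclockwise. Its angular momentum is $J_K=\sqrt{2q(1+\ecc)}$. Let
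\[
\calS=\{|\Im t|<\tau\},\qquad d=d(t)=\min_\pm|t\mp i\tau| .
\]

\begin{lemma}\label{lem:kepler}
The functions $Z_j^K$ and $r_K$ are holomorphic and nonzero on $\calS$, and $Z_2^K(t)=Z_1^K(-t)$. Moreover:
\begin{enumerate}
\item For real $t$, $r_K/|t|$ is nonincreasing in $|t|$, and $r_K^3\geq(9-o(1))t^2$ uniformly as $|t|/\tau\to\infty$.
\item Fix $C_0$. For $\Im t\geq0$ and $|t|\leq C_0\tau$ we have $|Z_1^K|\approx\tau^{-1/3}d$, $|Z_2^K|\approx\tau^{2/3}$, and
\[
(Z_2^K)^2r_K^{-5}=\Theta\,(\tau+it)^{-\frac52}\big(1+O(\sqrt{d/\tau})\big),\qquad\Theta:=\frac{(1+\ecc)^{3/4}r_+^{3/4}}{2\ecc^2}.
\]
\item On $\calS$ we have $|\dot Z_j^K/Z_j^K|\lesssim d^{-1}$ and $|r_K|\gtrsim d^{2/3}$. For $|t|\geq2\tau$, $|Z_j^K(t)|=r_K(\Re t)e^{O(\tau/|t|)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\ecc=\sec\vartheta$, so that $\tan\vartheta=4/p$. The standard parametrization of the hyperbola is
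\[
t=\tau\frac{\ecc\sinh H-H}{\tan\vartheta-\vartheta},\qquad r_K=q\frac{\ecc\cosh H-1}{\ecc-1},\qquad Z_{1,2}^K=-q\,\frac{\sinh^2\frac12(H\mp i\vartheta)}{\sin^2\frac12\vartheta}.
\]
Put $H=\vartheta\zeta$. Then $t/\tau$, $r_K/q$ and $Z_j^K/q$ are entire in $\zeta$. They depend continuously on $\vartheta$ in the compact interval $[0,\arctan(4/p_0)]$, with $t/\tau=\frac12(3\zeta+\zeta^3)$ at $\vartheta=0$.

On the strip $|\Im\zeta|\leq1$ we have $\Re\frac{dt}{d\zeta}>0$ except at $\zeta=\pm i$, and $\Re\frac{dt}{d\zeta}\gtrsim\tau(\Re\zeta)^2$. So $t/\tau$ is injective and uniformly proper on this strip, and $\Im t$ has the sign of $\Im\zeta$. On the boundary of the strip $|\Im t|\geq\tau$. Hence $\zeta$ is a holomorphic function of $t\in\calS$, which proves the first assertion.

For real $t$, the quantity $r_K-t\dot r_K$ is a positive multiple of $(\ecc-1)^2+\ecc(H\sinh H-2\cosh H+2)\geq0$. Also $r_K\geq q(1+\zeta^2)$ and $\dot r_K^2\geq4r_K^{-1}-J_K^2r_K^{-2}$. These facts give (1).

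Both $t-i\tau$ and $Z_1^K$ have a zero of order exactly two at $\zeta=i$, and no other zero in the strip. By compactness, in the region of (2) we have $d\approx\tau|\zeta-i|^2$, $|Z_1^K|\approx q|\zeta-i|^2$, $|Z_2^K|\approx q$, and $|\dot Z_j^K/Z_j^K|\lesssim d^{-1}$. At $\zeta=i$ we have $Z_2^K=2q(1+\ecc)/\ecc$. The identity $Z_2^K\dot Z_1^K-Z_1^K\dot Z_2^K=2iJ_K$ gives $r_K^2=2J_K(\tau+it)(1+O(|\zeta-i|))$. This proves (2).

Finally, $P_j=\dot Z_j^K/Z_j^K$ and $P=r_K^{-3}$ solve $\dot P_j=-P_j^2-2P$ and $\dot P=-\frac32(P_1+P_2)P$. For real $|t|\geq\tau$, part (1) gives $|P_j|\lesssim|t|^{-1}$ and $P\lesssim t^{-2}$. By scaling, these bounds persist on the complex disc of radius $c|t|$ about $t$. Together with (2) this proves (3).
\end{proof}

We look for the true orbit in the form $Z_j=Z_j^K(1+\alpha_j)$. The second equation in \eqref{system} becomes
\begin{equation}\label{alpha}
\ddot\alpha_j+2P_j\dot\alpha_j-3r_K^{-3}(\alpha_1+\alpha_2)=f_j,
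\end{equation}
where $P_j=\dot Z_j^K/Z_j^K$ and
\begin{equation}\label{fj}
f_j=(1+\alpha_j)(2r_K^{-3}-2r^{-3}+K_j)-3r_K^{-3}(\alpha_1+\alpha_2)=O(d^{-2}|\alpha|^2+|K_j|).
\end{equation}
We write $|\alpha|=\max_j|\alpha_j|$ and work on the half strip
\[
\calS_-=\{\Re t\leq1,\ |\Im t|\leq y_*\},\qquad y_*:=\tau-1 .
\]

\begin{lemma}\label{lem:orbit}
Let $f$ be given on a horizontal half line of $\calS_-$, with $|f|\leq d^{-7/2}$. Then \eqref{alpha} has a unique solution which is $O(d^{-3/2})$, and it satisfies $|\alpha|+d|\dot\alpha|\lesssim d^{-3/2}$. If $f$ is holomorphic on $\calS_-$ with this bound, so is $\alpha$.
\end{lemma}

\begin{proof}
The equation is equivalent to
\[
\alpha_j(t)=\int_{-\infty}^t\int_{-\infty}^{t''}\frac{Z_j^K(t')^2}{Z_j^K(t'')^2}\big(3r_K^{-3}(\alpha_1+\alpha_2)+f_j\big)(t')\,dt'dt'',
\]
with horizontal paths. By Lemma \ref{lem:kepler} the ratio is bounded by $Cd(t')^2/d(t'')^2$. Hence the kernel is $O(d(t')^2/d(t))$, and $f$ contributes $O(d^{-3/2})$.

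On $\Re t\leq-C_0\tau$ we may take $C=1+o(1)$ as $C_0\to\infty$, and $6|r_K|^{-3}\leq(\frac23+o(1))d^{-2}$. In the norm $\sup d^{3/2}|\alpha|$, the operator acting on $\alpha$ therefore has norm at most $\frac23\cdot\frac43+o(1)<1$ in this region. Fix $C_0$ accordingly.

On $\Re t\geq-C_0\tau$, the operator acting on $d^{3/2}\alpha$ is a Volterra operator with kernel $O(d|r_K|^{-3})=O(\tau^{-1/2}d^{-1/2})$, evaluated at $t'$. The integral of this bound over the region is $O(1)$. So the Neumann series converges uniformly, and all the assertions follow.
\end{proof}

\subsection{Construction of the Solution}
We pass to the frame rotating with angular velocity
\[
\kappa=\frac{7\log\tau}{20\,\tau}.
\]
For real $t$ let $U=e^{\kappa t\Omega}u$, and let $\hat X$ have coordinates $\hat Z_1=e^{-i\kappa t}Z_1$ and $\hat Z_2=e^{i\kappa t}Z_2$. By rotation invariance, \eqref{system} is equivalent to
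\begin{equation}\label{rotating}
\dot U=L_\kappa U+N(U)+F(\hat X,U),
\end{equation}
together with \eqref{alpha} and \eqref{fj}, where $K_j=K_j(\hat X,U)$. It is this system that we solve for complex $t$. The choice of $\kappa$ is made so that, on $\calS_-$,
\begin{equation}\label{small}
\min_j|\hat Z_j^K|\gtrsim\tau^{\frac1{60}},\qquad\delta_{\hat X^K}\lesssim\delta:=\tau^{-\frac15}d^{-\frac{11}{10}}.
\end{equation}
To check this, we may assume $\Im t\geq0$ by symmetry. Put $\mu=e^{\kappa\Im t}$. Since $\kappa x\leq\frac7{20}(1+\log x)$ for $1\leq x\leq\tau$, we have $(\tau/d)^{7/20}\lesssim\mu\leq\tau^{7/20}$. For $|t|\leq2\tau$, Lemma \ref{lem:kepler} gives $|\hat Z_1^K|\approx\mu\tau^{-1/3}d$ and $|\hat Z_2^K|\approx\mu^{-1}\tau^{2/3}$, whence
\[
\delta_{\hat X^K}\lesssim\tau^{-\frac15}d^{-\frac95}+\tau^{-\frac45}d^{-\frac12}\lesssim\delta .
\]
For $|t|\geq2\tau$ it gives $|\hat Z_j^K|\gtrsim\mu^{-1}d^{2/3}$ and $\delta_{\hat X^K}\lesssim\tau^{7/10}d^{-2}\lesssim\delta$. This proves \eqref{small}.

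\begin{proposition}\label{prop:in}
For large $\tau$ the system \eqref{alpha}--\eqref{rotating} has a solution which is holomorphic on $\calS_-$, corresponds to a real solution of \eqref{system} for real $t$, and satisfies
\[
\|U\|_{4,4,1}\lesssim\delta,\qquad|\alpha|\lesssim\tau^{-\frac15}d^{-\frac32}.
\]
For real $t$,
\begin{equation}\label{real}
\|u\|_{4,4,1}\lesssim r^{-3},\qquad|\alpha|+d|\dot\alpha|\lesssim\tau^{-\frac32}d^{-\frac32},\qquad\|u\|_E=\tfrac{\sqrt3}2r^{-3}\big(1+O(\tau^{-1})\big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} Consider the linear response
\[
U_0(t)=\int_0^\infty e^{\theta L_\kappa}F(\hat X^K(t-\theta),0)\,d\theta .
\]
By rotation invariance the integrand equals $e^{\theta L}F_\theta$, where $F_\theta$ is $F(\cdot,0)$ evaluated at $(e^{-i\kappa t}Z_1^K(t-\theta),e^{i\kappa t}Z_2^K(t-\theta))$. Lemmas \ref{lem:nonlinear} and \ref{lem:kepler} give $\|\partial_\theta^nF_\theta\|_{5,4,0}\lesssim(\delta_{\hat X^K}d^{-n})(t-\theta)$ for $n\leq2$. Two integrations by parts yield
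\begin{equation}\label{U0}
\|U_0(t)+L^{-1}F(\hat X^K(t),0)\|_{5,4,0}\lesssim d(t)^{-1}\sup_{\theta\geq0}\delta_{\hat X^K}(t-\theta).
\end{equation}
In particular $\|U_0\|_{5,4,0}\lesssim\delta$.

\emph{Step 2.} Let $\gamma=\tau^{1/10}\delta$ and $\sigma(t)=5-3\int_0^\infty\gamma(t-\theta)d\theta\in[4,5]$. Consider pairs $(U,\alpha)$ whose components $U_\ell$, $\alpha_j$ are continuous on $\calS_-$ and holomorphic inside, with the norm
\[
\sup_{\calS_-}\delta^{-1}\|U\|_{\sigma,4,\gamma}+\sup_{\calS_-}\tau^{\frac15}d^{\frac32}|\alpha| .
\]
We map $(U,\alpha)$ to the pair formed by
\[
U_0+\int_0^\infty e^{\theta L_\kappa}G(t-\theta)d\theta,\qquad G=N(U)+F(\hat X,U)-F(\hat X^K,0),
\]
and by the solution given by Lemma \ref{lem:orbit} for the source \eqref{fj}. This map preserves holomorphy.

On a ball of fixed radius we have $\|U\|_{\sigma,4,\gamma}+|\alpha|\lesssim\delta\ll\gamma$. Lemma \ref{lem:nonlinear} and \eqref{small} give
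\[
\|G\|_{\sigma,3,\gamma}\lesssim\delta^2,\qquad|f|\lesssim d^{-2}|\alpha|^2+d^{-\frac43}\delta^2\lesssim\tau^{-\frac25}d^{-\frac72},
\]
and the corresponding bounds for differences. Apply Lemma \ref{lem:linear} on each horizontal line, and Lemma \ref{lem:orbit}. The map is then $(U_0,0)+O(\tau^{-1/10})$, with Lipschitz constant $O(\tau^{-1/10})$, so it has a unique fixed point in a suitable ball. The map commutes with $(U,\alpha_1,\alpha_2)(t)\mapsto\overline{(U,\alpha_2,\alpha_1)(\bar t)}$, so the solution is real for real $t$.

\emph{Step 3.} For real $t$ we have $\delta_{\hat X^K}=r_K^{-3}$, which increases up to $t=0$, and $d\geq\tau$. Also $\|G\|_{\sigma,3,\gamma}\lesssim\delta(\|U\|_{\sigma,4,\gamma}+r_K^{-3})$. By Lemma \ref{lem:linear} and \eqref{U0}, the supremum $Q(t)$ of $\|U\|_{\sigma,4,\gamma}$ over $(-\infty,t]$ satisfies $Q\lesssim r_K^{-3}+\tau^{-1/10}Q$. This is the first bound in \eqref{real}. It implies $|f|\lesssim d^{-5}\leq\tau^{-3/2}d^{-7/2}$, which gives the second.

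Consequently $\|G\|_E\lesssim r_K^{-3}(d^{-2}+|\alpha|)$, and
\[
u=-L^{-1}F(X^K,0)+O(\tau^{-1}r^{-3})\quad\text{in }\|\cdot\|_E .
\]
The degree two part of the main term has $\varphi_2=0$, and its $h_2$ is $\frac52r_K^{-3}$ times a Legendre polynomial of degree two. Its energy is $\frac32\cdot\frac25\cdot\frac{25}4\cdot\frac15r_K^{-6}=\frac34r_K^{-6}$. The higher degrees have energy $O(r^{-8})$.
\end{proof}

Letting $t\to-\infty$ shows that $\tE=\frac12v_0^2$. By \eqref{quadratic}, \eqref{E1} and \eqref{real} we have $\frac{d^2}{dt^2}r^2\geq r^{-1}$ for $t\leq1$, while $|r\dot r|\lesssim r^2\tau^{-4}$ at $t=0$. Thus $r$ has a single critical point, at a time $O(\tau^{-2})$, and $\arg Z_1=O(\tau^{-3})$ there.

We translate time and rotate the solution so that
\begin{equation}\label{normalization}
\dot r(0)=0,\qquad Z_1(0)=Z_2(0)>0 .
\end{equation}
We keep the notation $U$, $\alpha$ for the new solution, with the same $X^K$. By Lemma \ref{lem:kepler}(3), for $\Re t\leq\frac12$ and $|\Im t|\leq y_*$ we still have
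\begin{equation}\label{apriori}
\|U\|_{4,4,1}\lesssim\delta,\qquad|\alpha|\lesssim\tau^{-\frac15}.
\end{equation}

\section{Tidal Energy}\label{sec:tidal}

\subsection{The Free Oscillation}
Let $\mathcal R(h,\varphi)(\omega)=(h,-\varphi)(\omega_1,-\omega_2,\omega_3)$. The mirror image
\[
u^*(t)=\mathcal Ru(-t),\qquad Z_1^*(t)=Z_2(-t),\qquad Z_2^*(t)=Z_1(-t)
\]
solves \eqref{system} and is round at $t=+\infty$. In the rotating frame it is $U^*(t)=\mathcal RU(-t)$, and $(U^*,\alpha^*)$ satisfies \eqref{apriori} for $\Re t\geq-\frac12$. By \eqref{normalization}, $X$ and $X^*$ have the same position and velocity at $t=0$. The next proposition is the key step of the paper.

\begin{proposition}\label{prop:split}
Let $u_\sharp$ be the real element of degree two with
\[
u_\sharp^+=i\mathcal M(\omega_1+i\omega_2)^2,\qquad\mathcal M=\sqrt{2\pi}\,\lambda^{\frac32}\Theta e^{-\lambda\tau}.
\]
Then $\|u_\sharp\|_E=\epsilon$ and $\|u(0)-u^*(0)-u_\sharp\|_{2,4,0}\lesssim\tau^{-1/5}\epsilon$.
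\end{proposition}

\begin{proof}
Since $\langle|\omega_1+i\omega_2|^4\rangle=\frac8{15}$, we have $\|u_\sharp\|_E^2=\frac45\mathcal M^2=\Es$. Let $\nu=\lambda-2\kappa<1$, and note that
\begin{equation}\label{size}
\epsilon\approx\tau^{\frac12}e^{-\lambda\tau}\approx\tau^{-\frac15}e^{-\nu y_*}.
\end{equation}

\emph{Step 1. The difference at $iy_*$.} Let $a$ and $a^*$ be the coefficients of $(\omega_1+i\omega_2)^2$ in $U_2^+$ and $(U^*)_2^+$. The coefficient of this harmonic in $k_2(X,\omega)$ is $\frac38Z_2^2r^{-5}$. By \eqref{rotating}, \eqref{apriori} and Lemma \ref{lem:nonlinear},
\[
\frac d{dt}(e^{i\nu t}a)=\frac{3\sqrt2\,i}8e^{i\lambda t}(Z_2^K)^2r_K^{-5}+e^{i\nu t}O(\tau^{-\frac15}\delta),
\]
and $a^*$ satisfies the same relation. We integrate along $\Im t=y_*$, from the left for $a$ and from the right for $a^*$. This gives
\[
e^{-\nu y_*}(a-a^*)(iy_*)=\frac{3\sqrt2\,i}8\int_{\Im t=y_*}e^{i\lambda t}(Z_2^K)^2r_K^{-5}dt+O(\tau^{-\frac25}e^{-\nu y_*}).
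\]
By Lemma \ref{lem:kepler}, on this line $(Z_2^K)^2r_K^{-5}=\Theta(\tau+it)^{-5/2}+O(d^{-2})$. The remainder contributes $O(e^{-\lambda\tau})$, and
\[
\int_{\Im t=y_*}e^{i\lambda t}(\tau+it)^{-\frac52}dt=\frac{2\pi\lambda^{3/2}}{\Gamma(5/2)}e^{-\lambda\tau}.
\]
Therefore
\begin{equation}\label{top}
e^{-\nu y_*}(a-a^*)(iy_*)=i\mathcal M+O(\tau^{-\frac15}\epsilon).
\end{equation}

\emph{Step 2. The equation on the imaginary axis.} For $0\leq y\leq y_*$ we have $d=d(iy)=1+y_*-y$. Set
\[
V(y)=e^{\nu(y_*-y)}(U-U^*)(iy),\qquad[\,\cdot\,]_s=\|\cdot\|_{2,s,0},\qquad Q=\sup_{[0,y_*]}[V]_4<\infty .
\]
The function $\beta(y)=(\alpha-\alpha^*)(iy)$ has zero Cauchy data at $y=0$. By \eqref{alpha}, \eqref{fj} and Lemma \ref{lem:nonlinear},
\[
|\beta''|\lesssim d^{-1}|\beta'|+d^{-2}\big(|\beta|+Qe^{-\nu(y_*-y)}\big).
\]
Apply Gronwall's inequality to $d^{-1}|\beta|+|\beta'|$, and use $1\leq d(iy')/d(iy)\leq1+y-y'$ for $y'\leq y$. We obtain
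\[
|\beta(y)|\lesssim Q\int_0^y(1+y-y')^Ce^{-\nu(y_*-y')}dy'\lesssim Qe^{-\nu(y_*-y)}.
\]
Subtracting the two copies of \eqref{rotating} gives
\begin{equation}\label{vertical}
V'=(iL_\kappa-\nu)V+G,\qquad[G]_{s-\frac32}\lesssim\delta([V]_s+Q),\quad s=4,5 .
\end{equation}
Here we used \eqref{compare} and Lemma \ref{lem:nonlinear} with $\gamma=1$. To bound $[V]_5$ we use $Q$ for $\ell\leq d$, and \eqref{apriori} for $\ell>d$:
\[
[V]_5\lesssim dQ+\delta e^{\nu d}\sup_{\ell>d}\ell^{\frac32}e^{-2\ell}\lesssim dQ+\tau^{-\frac15}.
\]
Both $d\delta$ and $\int\delta\,dy$ are $O(\tau^{-1/5})$. It follows that
\begin{equation}\label{Gbound}
\sup_{[0,y_*]}[G]_{\frac72}+\int_0^{y_*}[G]_{\frac52}dy\lesssim\varrho:=\tau^{-\frac15}(Q+\tau^{-\frac15}).
\end{equation}

\emph{Step 3. Solving \eqref{vertical}.} Let $V_{\ell m}^\pm$ be the component of $V_\ell^\pm$ on which $\Omega=im$. The operator $iL_\kappa-\nu$ acts on it as multiplication by $\pm\lambda_\ell-\kappa m-\nu$. Write $n_\ell^\pm=e^{2\ell}\ell^4|V_\ell^\pm|$. By \eqref{apriori} we have $n_\ell^\pm(y_*)\lesssim\tau^{-1/5}$ for all $\ell$, and $n_\ell^\pm(y)\lesssim e^{\tau-\ell}\leq\varrho$ for $\ell>\tau^{3/2}$. For $\ell\leq\tau^{3/2}$ we have $\kappa\ell=o(\sqrt\ell)$, and there are three cases.

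For the sign $+$ and $\ell\geq3$, the multiplier is at least $c\sqrt\ell$. We integrate down from $y_*$, which gains half a derivative, and use the first term in \eqref{Gbound}:
\[
n_\ell^+(y)\lesssim\tau^{-\frac15}e^{-c(y_*-y)}+\varrho .
\]
For the sign $+$ and $\ell=2$, the multiplier is $(2-m)\kappa\geq0$. We use the second term in \eqref{Gbound}:
\[
V_{2m}^+(y)=e^{-(2-m)\kappa(y_*-y)}V_{2m}^+(y_*)+O(\varrho).
\]
For the sign $-$, the multiplier is at most $-c\sqrt\ell$, and we integrate up from $0$. Since $V(0)$ is real, $n_\ell^-(0)=n_\ell^+(0)$. Thus
\[
n_\ell^-(y)\lesssim n_\ell^+(0)+\varrho .
\]
Together these estimates give $Q\lesssim\tau^{-1/5}+\varrho$. Hence $Q\lesssim\tau^{-1/5}$ and $\varrho\lesssim\tau^{-2/5}$.

Finally, $e^{-\kappa y_*}\approx\tau^{-7/20}$. So up to $O(\tau^{-2/5})$ in the weighted norm, $V^+(0)$ equals $V_{22}^+(y_*)$. We multiply by $e^{-\nu y_*}$ and use \eqref{size} and \eqref{top}.
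\end{proof}

\subsection{The Outgoing Solution}
From now on time is real, so that $d\approx\tau+|t|$, and we work with \eqref{system}. The second alternative in the next proposition is needed only for Theorem \ref{capture}.

\begin{proposition}\label{prop:stable}
Fix $\sigma_0\in(0,2]$ and $C_1$, on which the constants below may depend. Let $I=[0,T]$ or $[-T,0]$, with $T\leq c\epsilon^{-1}$. Let $(\bar u,\bar X)$ be a real solution on $I$ with
\[
\|\bar u\|_{\sigma_0,4,0}\leq C_1(d^{-2}+\epsilon),\qquad\big||\bar X|/r_K-1\big|\leq C_1\tau^{-\frac15}.
\]
Prescribe real data for $\tilde u=u-\bar u$ and $\xi=X-\bar X$ at one endpoint of $I$, with
\[
\|\tilde u\|_{\sigma_0,4,0}+|\xi|+|\dot\xi|\leq\epsilon'\leq C_1\epsilon .
\]
Assume either that this endpoint is $0$, and set $n=\tau^{-1/2}d^{3/2}$, or that it is $\pm T$ and $\xi=\dot\xi=0$ there, and set $n=\tau^{1/2}d^{-2/3}$. Then $(u,X)$ exists on $I$, and
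\[
\|\tilde u\|_{\frac{\sigma_0}2,4,0}\lesssim\epsilon',\qquad|\xi|+d|\dot\xi|\lesssim\epsilon'n,\qquad
\|\tilde u(t)-e^{tL}\tilde u(0)\|_{\frac{\sigma_0}4,4,0}\lesssim\epsilon'(\tau^{-\frac23}+\epsilon|t|).
\]
\end{proposition}

\begin{proof}
The equations for the difference have the form $\dot{\tilde u}=L\tilde u+G$ and $\ddot\xi=2\nabla^2k(\bar X)\xi+f$. The matrix here has norm $4|\bar X|^{-3}$. This is $O(\tau^{-2})$ everywhere, and at most $\frac12t^{-2}$ for $|t|\geq C_0\tau$. Note that $a(a-1)>\frac12$ for $a=\frac32$ and for $a=-\frac23$. We compare with $|t|^a$ for $|t|\geq C_0\tau$ and use Gronwall's inequality for $|t|\leq C_0\tau$. In both cases this gives
\[
\sup_In^{-1}(|\xi|+d|\dot\xi|)\lesssim\epsilon'+\sup_In^{-1}d^2|f| .
\]
Let $\gamma=\Lambda(d^{-7/6}+\epsilon)$, with $\Lambda$ large. Let $\sigma$ decrease from $\sigma_0$ at the rate $3\gamma$, starting at the endpoint where the data are given. Then $\sigma\geq\frac34\sigma_0$ on $I$, provided $c$ is small and $\tau$ is large in terms of $\Lambda$.

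On a ball of radius $O(\epsilon')$ for the norm $\sup_I\|\tilde u\|_{\sigma,4,\gamma}+\sup_In^{-1}|\xi|$, we have $|\xi|/r\lesssim\epsilon^{1/6}$. Lemma \ref{lem:nonlinear} gives
\begin{align*}
\|G\|_{\sigma,3,\gamma}&\lesssim(d^{-2}+\epsilon)\epsilon'+r^{-4}|\xi|\lesssim(\tau^{-\frac12}d^{-\frac76}+\epsilon)\epsilon',\\
|f|&\lesssim r^{-4}(|\xi|^2+\epsilon'+r^{-1}|\xi|)\lesssim\tau^{-\frac12}\epsilon'nd^{-2},
\end{align*}
and the corresponding bounds for differences. By Lemma \ref{lem:linear}, the solution map has Lipschitz constant $O(\Lambda^{-1}+\tau^{-1/2})$. It is a contraction of the ball, which proves the first two estimates. Lemma \ref{lem:nonlinear} with $s=6$ now shows that the bound for $G$ also holds in $\|\cdot\|_{\sigma_0/4,4,0}$. Duhamel's formula gives the last estimate.
\end{proof}

At large distances the tidal energy is frozen, and no regularity estimate is needed to see this. We use the theorem of Burchard and Chambers \cite{BC}: if $D\subset\mathbb R^3$ has the volume of the unit ball $B$, then
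\begin{equation}\label{BC}
\inf_{\bfx}|D\triangle(B+\bfx)|^2\lesssim\iint_{B\times B}\frac{d\bfy\,d\bfy'}{|\bfy-\bfy'|}-\iint_{D\times D}\frac{d\bfy\,d\bfy'}{|\bfy-\bfy'|}.
\end{equation}
Let $J=X\times\dot X$. The definition of $W$, Newton's law, and \eqref{E1} make sense for $D=\calB_1-\bfx_1$ of any shape.

\begin{lemma}\label{lem:frozen}
Consider a classical solution of \eqref{euler} on an interval starting at $t_1$, on which $\operatorname{diam}D\leq10$ and $r\geq r(t_1)\gtrsim\epsilon^{-3/5}$. Suppose that $|J|\leq\frac\tau2$, $|\dot X|\leq1$ and $\Et\leq2\epsilon^2$ at $t_1$. Then on this interval $|J|\leq\tau$, $\ddot r\leq-r^{-2}$, and
\[
|W|+|\scE_1-\scE_1(t_1)|+|\Et-\Et(t_1)|\lesssim\epsilon^{\frac52}.
\]
\end{lemma}

\begin{proof}
By continuity we may assume $|J|\leq\tau$ and $\Et\leq4\epsilon^2$. By \eqref{BC}, $D$ differs from a unit ball by a set of measure $O(\epsilon)$. Since $D$ is bounded and $\int_D\bfy=0$, the center of this ball is $O(\epsilon)$. So $|D\triangle B|\lesssim\epsilon$. As $W=0$ for $D=B$, we get
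\[
|W|+r|\nabla_XW|+|\dot J|\lesssim\epsilon r^{-3}.
\]
Hence $\ddot r=|J|^2r^{-3}-2r^{-2}+O(r^{-4})\leq-r^{-2}$. In particular $r$ has at most two intervals of monotonicity. The speed is bounded by conservation of energy, so
\begin{equation}\label{rint}
\int r^{-2}dt\leq2\sup|\dot r|\lesssim1 .
\end{equation}
Thus $J$ changes by $O(\epsilon)$. Since $|\dot X|\leq|\dot r|+\tau r^{-1}$, \eqref{E1} shows that $\scE_1$ and $\Et$ change by $O(\epsilon\tau r(t_1)^{-3})=O(\epsilon^{5/2})$. This improves both assumptions.
\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{threshold}}

\begin{proof}[Proof of Theorem \ref{main}]
For $t\leq0$ the assertions follow from Proposition \ref{prop:in}, the paragraph after it, and \eqref{quadratic}, since $r=2\eta^{-1}$. For $t\geq0$ we apply Proposition \ref{prop:stable} with $(\bar u,\bar X)=(u^*,X^*)$ and $\sigma_0=2$. The data are controlled by Proposition \ref{prop:split}. We obtain a solution up to $t=c\epsilon^{-1}$, with $\|u-u^*\|_{1,4,0}\lesssim\epsilon$ and $|X-X^*|\lesssim\epsilon^{1/6}r$. Together with \eqref{real} and \eqref{quadratic}, this proves \eqref{adiabatic}.

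By \eqref{E1},
\[
\tfrac12\tfrac{d^2}{dt^2}r^2\geq8\tE+2r^{-1}-C(r^{-6}+\epsilon^2).
\]
The right side is positive if $\tE\geq C\epsilon^2$. Otherwise $r\lesssim d^{2/3}+v_0t\lesssim\epsilon^{-2/3}$, and it is again positive. So $r$ increases for $t>0$.

At $t_1$ we have $r\gtrsim\epsilon^{-3/5}$, $\|u^*\|_{1,4,0}\lesssim\epsilon^{9/5}$, and $\epsilon t_1=\epsilon^{1/10}$. Propositions \ref{prop:split} and \ref{prop:stable} therefore give
\begin{equation}\label{profile}
\|u(t_1)-e^{t_1L}u_\sharp\|_{\frac12,4,0}\lesssim\tau^{-\frac15}\epsilon .
\end{equation}
Since $\tau^{-1/5}\approx\eta_+^{3/10}$, \eqref{quadratic} yields \eqref{residual} at $t_1$. Also $|J(t_1)|\lesssim|J(0)|+\int r^{-3}dt\lesssim\tau^{1/3}$, and $|\dot X|$ is small. Lemma \ref{lem:frozen} extends \eqref{residual} to $[t_1,c\epsilon^{-1}]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
Lemma \ref{lem:frozen} applies as long as $r\geq r(t_1)$. It shows that \eqref{residual} holds, and that both $\scE_1$ and $\Eo$ equal $\tE-\Es+O(\eta_+^{3/10}\Es)$. We also have
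\begin{equation}\label{radial}
\dot r^2=8\scE_1+4r^{-1}-|J|^2r^{-2},\qquad|J|^2\ll r .
\end{equation}
In case (1), $\scE_1\geq\frac12(\tE-\Es)$. Then $\dot r\geq2(\tE-\Es)^{1/2}$, and $r$ never returns to $r(t_1)$.

In case (2), let $\mu=\Es-\tE$. Both $\scE_1$ and $\Eo$ are at most $-\frac12\mu$, so $r\leq\mu^{-1}$ and $\ddot r\leq-\mu^2$. A positive function can have these two properties only on an interval of length at most $\sqrt8\,\mu^{-3/2}$.
\end{proof}

\begin{remark}\label{finite}
Suppose that the bodies are round at a finite time $T_0$, and move with the position and velocity of $X^K(T_0)$. Steps 1 and 2 of Proposition \ref{prop:in} apply on the real interval $[T_0,1]$, with all integrals starting at $T_0$ and with uniform bounds. The new boundary terms in Step 1 are $O(\delta(T_0))$.

As $T_0\to-\infty$ the functions $U_\ell$, $\alpha$, $\dot\alpha$ are equicontinuous. By dominated convergence every limit solves the fixed point equation on $(-\infty,1]$, so it is the incoming solution. The states at closest approach therefore converge in $\|\cdot\|_{2,4,0}$. Once $|T_0|$ is large, depending on $b$ and $v_0$, Proposition \ref{prop:stable} gives \eqref{residual} and Theorem \ref{threshold} for these data as well. The same argument applies if $X^K$ depends on $T_0$ and converges, as it does for the data in \cite{MS}.
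\end{remark}

\section{The Bound Arc}\label{sec:arc}

\subsection{The Equations near an Ellipsoid}
We now write
\[
\calB_1=\bfx_1+AD,\qquad\bfv(\bfx_1+A\bfy)=\bfx_1'+SA\bfy+A^{-T}\nabla\phi(\bfy).
\]
Here $\det A=1$, the matrix $S$ is symmetric and trace free, and $\nabla\cdot(\sg^{-1}\nabla\phi)=0$ with $\sg=A^TA$. We define $h$, $\varphi$, $\bfu$ from $D$ and $\phi$ as before. We impose \eqref{constraints} and, in addition, $h_2=\varphi_2=0$. The unknown is $w=\sum_{\ell\geq3}(h_\ell,\varphi_\ell)$.

Let $\dot A=(S+S')A$, where $S'$ is a symmetric trace free matrix to be determined. At $\bfy=e^h\omega$ the velocity in the $\bfy$ coordinates is $\bfV=\sg^{-1}\bfu-A^{-1}S'A\bfy$. The boundary equations are
\begin{equation}\label{affine}
\begin{split}
h_t&=e^{-h}\bfV\cdot(\omega-\snabla h),\\
\varphi_t&=\tfrac12\bfu\cdot\sg^{-1}\bfu-e^{-h}\bfV\cdot\snabla\varphi-\tfrac12A\bfy\cdot(\dot S+S^2)A\bfy-\Psi+\calT ,
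\end{split}
\end{equation}
where $\Psi$ and $\calT$ are computed for the body $AD$ at the point $A\bfy$. The degree two components of \eqref{affine} are linear equations for $S'$ and $\dot S$. They are invertible for small $h$ and $\sg-I$, and we use them to define $S'$ and $\dot S$. The components of degree at most one follow from the others as in Lemma \ref{lem:equiv}.

Write $A=\mathsf O\sg^{1/2}$, with $\mathsf O$ a rotation about the vertical axis. Set $\check X=\mathsf O^TX$ and $z=(\frac12\log\sg,\mathsf O^TS\mathsf O)$. We identify a pair $z=(z_1,z_2)$ with the element $(\omega\cdot z_1\omega,\frac12\omega\cdot z_2\omega)$ of $\calY_2^2$.

\begin{lemma}\label{lem:affine}
For small $z$ the equations take the form
\begin{equation}\label{zw}
\begin{gathered}
\dot w=L(z)w+N(z,w)+F(\check X,z,w),\\
\dot z=\mathsf f(z)+O(r^{-3}+\|w\|_{0,4,1}^2),\qquad|\dot{\mathsf O}|\lesssim|z|^2+\|w\|_{0,4,1}^2 .
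\end{gathered}
\end{equation}
Here $\mathsf f(z)=Lz+O(|z|^2)$ is analytic. The terms $N$ and $F$ are holomorphic in $z$ and obey Lemma \ref{lem:nonlinear}. We have $F(\check X,z,0)=O(r^{-4})$, and its part of degree at least six is $O(r^{-7})$. Finally $L(0)=L$, and $L(z)$ preserves each $\calY_\ell^2$.
\end{lemma}

\begin{proof}
First let $w=0$ and omit $\calT$. Inside an ellipsoid the potential is an even quadratic polynomial. By the definition of $\dot S$, the function $\frac12A\bfy\cdot(\dot S+S^2)A\bfy+\psi_1$ is therefore $\frac12a(z)|\bfy|^2$ plus a constant, for some scalar $a(z)$. So \eqref{affine} holds exactly, and this defines $\mathsf f$. With $\dot S$ fixed and $S'=0$, the linearization of \eqref{affine} is
\[
L(z)(h,\varphi)=(\mathcal N\varphi,-ah+\mathcal Kh),\qquad\mathcal N\varphi=\omega\cdot\sg^{-1}\nabla\phi,\qquad\mathcal Kh=\frac3{4\pi}\int_{\mathbb S^2}\frac{h(\omega')\,d\omega'}{|A(\omega-\omega')|}.
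\]
Both $\mathcal N$ and $\mathcal K$ are self-adjoint. For polynomial data on the sphere, the Dirichlet problem has a polynomial solution of no higher degree. Hence $\mathcal N$ preserves each $\calY_0+\dots+\calY_\ell$, and by self-adjointness each $\calY_\ell$.

By its Fourier representation, $|A\bfy|^{-1}$ is a superposition of the Dirac measures $\delta_0(\bfy\cdot\theta)$, $\theta\in\mathbb S^2$. The average of an element of $\calY_\ell$ over the circle $\omega\cdot\theta=x$ is a multiple of the $\ell$th Legendre polynomial of $x$. These polynomials are orthogonal, so $\mathcal K$ also preserves each $\calY_\ell$.

Thus the linearization has no component of degree two. It follows that $S'=O(\|w\|_{0,4,1}^2)$, and that $\dot S$ differs from its value above by $O(r^{-3}+\|w\|_{0,4,1}^2)$. We include the part of this difference which is linear in $\calT$ in $F$. The bound for $\dot{\mathsf O}$ follows from the symmetry of $\dot AA^{-1}$.

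The proof of Lemma \ref{lem:nonlinear} now applies without change, since Lemma \ref{lem:elliptic} allows $\sg\neq I$. The bounds for $F(\check X,z,0)$ hold because the term of degree $n\geq2$ in the Taylor series of $\calT$ in $\bfy$ is $O(C^nr^{-n-1})$.
\end{proof}

\begin{lemma}\label{lem:block}
Suppose $|z|\lesssim\epsilon$ and $\epsilon^4+|\dot z-\mathsf f(z)|\lesssim\gamma$. Suppose also that $0<\gamma\leq1$, $|\dot\gamma|\leq1$, and that $\gamma$ has at most two intervals of monotonicity. If $\dot\sigma=-C\gamma$ with $C$ large, then the estimate of Lemma \ref{lem:linear} holds for $L(z)$ in place of $L_\kappa$, up to a constant factor.
\end{lemma}

\begin{proof}
Fix $\ell\geq3$. For $\zeta=(\sqrt{g_\ell}h_\ell,\sqrt\ell\varphi_\ell)$ the homogeneous equation is
\[
\dot\zeta=\lambda_\ell\mathsf J(I+B(z))\zeta ,
\]
where $\mathsf J$ is the standard symplectic matrix, $B$ is symmetric, and $B(0)=0$. By Lemma \ref{lem:elliptic}, $B$ is holomorphic and bounded uniformly in $\ell$.

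A Hamiltonian matrix is the sum of an antisymmetric part commuting with $\mathsf J$ and a symmetric part anticommuting with $\mathsf J$. We remove the symmetric terms of order $n=1,2,3$ in $z$, one after another, by substitutions $\zeta=e^{B_n(z)}\zeta'$. Here $B_n$ is homogeneous of degree $n$, symmetric, and anticommutes with $\mathsf J$. Such a substitution keeps the system Hamiltonian, and adds
\[
2\lambda_\ell\mathsf JB_n(z)-dB_n(z)Lz
\]
to the term of order $n$. As an operator on $B_n$, this expression has eigenvalues $i(\pm2\lambda_\ell+j\lambda)$ with $|j|\leq3$, and its spectral projections are bounded uniformly in $\ell$. Now $2\lambda_3/\lambda=\sqrt{60/7}$ is not an integer, and $2\lambda_4/\lambda>3$. So the inverse is $O(\lambda_\ell^{-1})$, and the $B_n$ are bounded uniformly in $\ell$.

After the three substitutions we have $|\zeta'|\approx|\zeta|$. The symmetric part of the new coefficient matrix is $O(\sqrt\ell\,\epsilon^4+|\dot z-\mathsf f(z)|)=O(\gamma\ell)$.

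While $\ell\leq\gamma^{-2}$ we use $|\zeta'|$ in place of $E_\ell$. While $\ell>\gamma^{-2}$ we have $\dot E_\ell\lesssim\gamma\ell E_\ell$ directly. We pass between these two regimes at most twice, so the proof of Lemma \ref{lem:linear} applies.
\end{proof}

\subsection{Proof of Theorem \ref{capture}}

\begin{proof}[Proof of Theorem \ref{capture}]
\emph{Step 1. The data at $t_1$.} Let $F_0(\check X)+F_1(\check X)z$ be the first order Taylor polynomial in $z$ of the part of $F(\check X,z,0)$ of degree $3\leq\ell\leq5$. Let $L_1(z)$ be the linear term of $L(z)$. Define
\[
w_a=w^{(0)}+w^{(1)}z+w^{(2)},\qquad w^{(0)}=-L^{-1}F_0,\qquad w^{(2)}=L^{-1}\big(\mathsf O^T\dot X\cdot\nabla_{\check X}\big)w^{(0)},
\]
where the linear map $w^{(1)}=w^{(1)}(\check X)$ solves
\[
w^{(1)}Lz-Lw^{(1)}z=L_1(z)w^{(0)}+F_1z .
\]
This equation is solvable because $\lambda_\ell\neq\lambda$ for $\ell\geq3$. Note that $w_a=O(r^{-4})$.

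At $t_1$ we take $X$ and $\dot X$ from the solution $(u,X)$ of Theorem \ref{main}, and set $\mathsf O=I$, $z=u_2(t_1)$, $w=w_a$. Let $u'$ describe this state in the coordinates of Section \ref{sec:eq}. By the implicit function theorem, $u'$ is analytic in $\omega$ and in the finitely many parameters $(z,w_a)$. Hence $u'=u_2(t_1)+O(\epsilon^2+r^{-4})$ in $\|\cdot\|_{\sigma_0,4,0}$, for an absolute constant $\sigma_0\in(0,\frac12]$. By \eqref{profile},
\begin{equation}\label{close}
\|u'-u(t_1)\|_{\sigma_0,4,0}\lesssim\tau^{-\frac15}\epsilon .
\end{equation}
The total energy of the new state is therefore $\frac12v_0^2+O(\tau^{-1/5}\epsilon^2)$.

\emph{Step 2. The past.} Apply Proposition \ref{prop:stable} from $t_1$ back to $0$, and then from $0$ to $-t_1$. In both cases the reference solution is that of Theorem \ref{main}, and $\epsilon'=O(\tau^{-1/5}\epsilon)$ by \eqref{close}. At $-t_1$ the new solution satisfies $\|u'\|_{0,4,1}\lesssim\tau^{-1/5}\epsilon$. The relative errors in $X$ and $\dot X$ are $O(\epsilon t_1^{5/6})=O(\epsilon^{1/4})$. With \eqref{quadratic} and conservation of energy, this proves the assertions at $t=-t_1$.

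\emph{Step 3. A priori estimates for the future.} Let
\[
\gamma=\Lambda(r^{-3}+\epsilon^{\frac{16}5}),\qquad\sigma=2-C\int_{t_1}^t\gamma ,
\]
with $\Lambda$ large. Consider a solution on an interval starting at $t_1$ on which $r\geq r(t_1)$, $z$ is small, and
\begin{equation}\label{bootstrap}
\|w\|_{\sigma,4,\gamma}\leq\Lambda^{-1}\gamma .
\end{equation}
Lemma \ref{lem:frozen} applies. Since $|z|^2\lesssim\Et+\|w\|_{0,4,1}^2$, it gives $|z|\lesssim\epsilon$. Since $v_0^2\leq\Es$, it also gives $-\scE_1\approx\epsilon^2$. As in the proof of Theorem \ref{threshold}, the interval has length $O(\epsilon^{-3})$. Moreover $|\dot X|\lesssim r^{-1/2}$, so \eqref{rint} gives $\int r^{-2}dt\lesssim\epsilon^{3/10}$. Thus $\sigma\geq1$. As $r$ is concave, Lemma \ref{lem:block} applies.

We insert $w_a$ into the first equation of \eqref{zw}. By construction, the terms of size $r^{-4}$, $r^{-4}|z|$ and $r^{-5}|\dot X|$ cancel. Every remaining term is $r^{-4}$ times one of
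\[
|z|^2,\quad |z|r^{-\frac32},\quad r^{-3},\quad|\dot z-Lz|,\quad|\dot{\mathsf O}|,
\]
or is smaller. So the error $G'$ satisfies
\[
\int\|G'\|_{2,4,0}\,dt\lesssim\int r^{-4}(\epsilon^2+r^{-3})\,dt\lesssim\epsilon^{\frac3{10}+\frac65+\frac95}=\epsilon^{\frac{33}{10}}.
\]
The difference $\tilde w=w-w_a$ vanishes at $t_1$ and solves $\dot{\tilde w}=L(z)\tilde w+G+G'$. By \eqref{bootstrap} and Lemma \ref{lem:affine},
\[
\|G\|_{\sigma,3,\gamma}\lesssim\Lambda^{-1}\gamma\|\tilde w\|_{\sigma,4,\gamma}.
\]
For large $\Lambda$, Lemma \ref{lem:block} gives $\|\tilde w\|_{\sigma,4,\gamma}\lesssim\epsilon^{33/10}$. Hence
\begin{equation}\label{improved}
\|w\|_{\sigma,4,\gamma}\leq C(r^{-4}+\epsilon^{\frac{33}{10}})\leq\tfrac14\Lambda^{-1}\gamma .
\end{equation}

\emph{Step 4. Continuation.} Start from any time at which \eqref{improved} holds. We freeze $\gamma$ and solve \eqref{zw} and Newton's law by contraction on an interval of length $\theta$, using Lemma \ref{lem:linear}. The only new term is $(L(z)-L)w$. Its size in degree $\ell$ is $O(\epsilon(\gamma^{-1}+\gamma\ell)E_\ell)$, so it contributes $O(\epsilon\theta\gamma^{-1}+\epsilon)$ to the Lipschitz constant. The solution thus extends, with \eqref{bootstrap}, by a time $\theta>0$ which depends only on $\epsilon$.

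Alternating this with Step 3, we continue the solution until the time $t_2=O(\epsilon^{-3})$ at which $r$ returns to $r(t_1)$. The function $r$ is strictly concave on $[t_1,t_2]$. By \eqref{radial} its maximum is comparable to $|\scE_1|^{-1}\approx\Es^{-1}$.
\end{proof}

\appendix

\section{Analytic Preparations}\label{app}

For $0\leq\sigma\leq5$, $3\leq s\leq6$ and $0\leq\gamma\leq1$, let $\calA=\calA^{\sigma,s,\gamma}$ be the space of complex functions on $\mathbb S^2$ with the norm
\[
\|f\|_\calA=\sup_{\ell\geq0}m_\ell|f_\ell|,\qquad m_\ell=e^{\sigma\ell}(1+\ell)^s\min(\sqrt{1+\ell},\gamma^{-1}).
\]
We use the same notation for functions which also depend on a real variable $x$, with $|f_\ell|$ replaced by $\sup_x|f_\ell(x)|$. Each $f_\ell$ is then assumed continuous in $x$, except for a possible jump at $x=0$.

\begin{lemma}\label{lem:algebra}
We have $\|ff'\|_\calA\lesssim\|f\|_\calA\|f'\|_\calA$, with an absolute constant.
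\end{lemma}

\begin{proof}
Let $j\leq n$. The product $f_jf_n'$ has a component of degree $\ell$ only if $|n-\ell|\leq j$, and in that case $m_\ell\lesssim e^{\sigma j}m_n$. Also $\|f_j\|_{L^\infty}\leq\sqrt{2j+1}\,|f_j|$. For given $j$ and $\ell$ there are at most $2j+1$ admissible values of $n$. By symmetry in $f$ and $f'$,
\[
m_\ell|(ff')_\ell|\lesssim\|f\|_\calA\|f'\|_\calA\sum_j(1+j)^{\frac32-s}.\qedhere
\]
\end{proof}

The rotation fields $\omega\times\snabla$ preserve $\calY_\ell$, and multiply its norm by $\sqrt{\ell(\ell+1)}$. So for $s\geq4$ the norm of $\snabla f$ in $\calA^{\sigma,s-1,\gamma}$ is comparable to that of $f-\langle f\rangle$ in $\calA^{\sigma,s,\gamma}$.

The following lemma is of a familiar type. See \cite{ABZ} for analytic graphs, and \cite{BJL} for nearly spherical domains in Sobolev spaces.

\begin{lemma}\label{lem:elliptic}
Let $\sg$ be a symmetric matrix near $I$, and let $h$ and $\snabla h$ be small in $\calA$. Let $\phi$ solve $\nabla\cdot(\sg^{-1}\nabla\phi)=0$ in $D$ with $\phi(e^h\omega)=\varphi$. Let $\psi$ be the decaying solution of $\nabla\cdot(\sg^{-1}\nabla\psi)=3\chi_D$ in $\mathbb R^3$. Then
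\[
\bfu=(\nabla\phi)(e^h\omega)\qquad\text{and}\qquad\snabla\Psi=\snabla\big(\psi(e^h\omega)\big)
\]
extend holomorphically in $(\sg,h)$ with values in $\calA$. The map $\varphi\mapsto\bfu$ is linear, $\|\bfu\|_\calA\lesssim\|\snabla\varphi\|_\calA$, and $\|\snabla\Psi\|_\calA\lesssim1$. All constants are absolute.
\end{lemma}

\begin{proof}
In the coordinates $\bfy=e^{x+h(\omega)}\omega$ the body is $\{x<0\}$. With $\mathcal D_h=(\omega-\snabla h)\partial_x+\snabla$,
\[
\nabla=e^{-x-h}\mathcal D_h,\qquad|\bfy|^2\,\nabla\cdot\sg^{-1}\nabla=(\mathcal D_h-\omega)\cdot\sg^{-1}\mathcal D_h .
\]
The coefficients do not depend on $x$. Both problems therefore take the form
\begin{equation}\label{flat}
(\partial_x^2+\partial_x+\slashed\Delta)\Phi=\partial_xf+\snabla\cdot{\bf f}+f' ,
\end{equation}
where $f$, ${\bf f}$, $f'$ are linear in $\mathcal D_0\Phi$. Their coefficients are holomorphic in $(\sg,h)$ and small in $\calA$. For $\psi$ we add $3e^{2x+2h}1_{x<0}$ to $f'$.

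In degree $\ell$ the operator in \eqref{flat} has the Green function
\[
\Gamma_\ell(x)=-\frac1{2\ell+1}\big(e^{\ell x}1_{x<0}+e^{-(\ell+1)x}1_{x>0}\big).
\]
The measures $\ell(1+\ell)\Gamma_\ell$, $(1+\ell)\Gamma_\ell'$ and $\Gamma_\ell''$ have uniformly bounded total variation. For $\ell=0$ we only need $\partial_x\Phi_0$. Also $\snabla$ changes the degree by at most one, and has size $O(1+\ell)$. Hence $(f,{\bf f},f')\mapsto\mathcal D_0\Phi$ is bounded on $\calA$.

For the Dirichlet problem we extend the sources by zero to $x>0$, and add $(\varphi_\ell-\Phi_\ell(0))e^{\ell x}$ to the solution. This gives the same bound with an extra term $O(\|\snabla\varphi\|_\calA)$.

By Lemma \ref{lem:algebra}, both problems are now solved by a Neumann series for $\mathcal D_0\Phi$, which converges uniformly in the complex parameters. For real parameters the resulting functions grow at most logarithmically as $\bfy\to0$ or $\bfy\to\infty$. The singularity at the origin is thus removable, and the functions coincide with $\phi$ and, up to a constant, with $\psi$. We conclude by evaluating at $x=0^-$.
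\end{proof}

\end{document}
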